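\documentclass{article}
\usepackage[margin=1.125in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\List}{\mathrm{List}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\title{Meeting the Johnson Bound with Reed-Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how far beyond the Johnson radius a Reed-Solomon (RS) code can be list decoded with lists of polynomial size. Our main result is that the Johnson bound is tight for RS codes at infinitely many constant rates, including rates arbitrarily close to $0$ and to $1$. In particular, no polynomial-time list decoder for all RS codes can improve on the fraction of errors corrected by the Guruswami-Sudan algorithm at these rates.

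More precisely, fix a prime power $q$, and consider the full-length RS code of length $n=q^t$, with $t$ even, and rate $R=1/q^2$ or $R=(1-1/q)^2$. We give an explicit word that has $n^{\Omega(\log n)}$ codewords within relative distance $1-\sqrt R+n^{-1/3}$. The list size is already superpolynomial once the number of errors exceeds the Johnson radius by $\omega(\sqrt n)$, and it is polynomial when the excess is $O(\sqrt n)$. The codewords are quotients of low-degree trace polynomials, as are the parity checks in the repair scheme of Guruswami and Wootters.
\end{abstract}

\section{Introduction}\label{sec:intro}
This paper is about counting the low-degree polynomials that pass through many of a given set of points. We are given a word $y\colon A\to F$, where $A$ is a set of $n$ elements of a finite field $F$. We want all polynomials of degree less than $k$ that agree with $y$ in at least $a$ places. This is the \emph{list decoding} problem for Reed-Solomon codes.

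When $a\ge\sqrt{kn}$, the problem is well understood. The Johnson bound \cite{Joh62} says that there are at most $n$ such polynomials, and the algorithm of Guruswami and Sudan \cite{GS99} finds them in polynomial time. For a code of rate $R=k/n$, this means that a $1-\sqrt R$ fraction of errors can be corrected. The best codes of rate $R$ do much better: they keep their lists small up to the \emph{capacity} $1-R$.

The Johnson bound uses nothing about a code except its distance, so it is natural to hope that the algebraic structure of RS codes gives more. Whether it always does is a long-standing question \cite{JH01,GR06,BKR10}:
\begin{quote}
\emph{At constant rate, can every Reed-Solomon code be list decoded beyond the Johnson radius with lists of polynomial size?}
\end{quote}
The answer is yes for \emph{most} choices of evaluation points in a large enough field. On the negative side, the superpolynomial lists that we are aware of require either a rate that tends to $0$ or a radius that tends to capacity.

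We show that the answer is no, using trace polynomials, a tool familiar from distributed storage. To repair an erased symbol of an RS code, Guruswami and Wootters \cite{GW16} start from a trace polynomial, which has small degree although all of its values lie in a subfield. They then divide it by one of its factors. Our construction has a similar form, with traces of \emph{quadratic} expressions. There are quasi-polynomially many of these with nearly minimal degree. If we choose them carefully, each has a factor whose removal leaves the \emph{same} leading part, and that leading part is our received word.

\paragraph{Our contributions.}
\begin{enumerate}
\item[(1)] \textbf{The Johnson bound is tight.} For every prime power $q$, full-length RS codes of rates $1/q^2$ and $(1-1/q)^2$ over even-degree extensions of $GF(q)$ have lists of size $n^{\Omega(\log n)}$ at radius $1-\sqrt R+o(1)$. For example, this applies at rates $1/16$, $1/4$ and $9/16$ in characteristic $2$.
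\item[(2)] \textbf{A matching upper bound on the list size.} For these codes we locate the end of the polynomial range up to a constant factor in the second-order term. At agreement $\sqrt{kn}-s\sqrt n$, the list size is polynomial if $s$ is bounded, and superpolynomial if $s\to\infty$.
\item[(3)] \textbf{A characterization, with further applications.} We characterize the subfield-valued polynomials for which the division works. We also give two applications of the resulting lists. In small characteristic, they keep RS codes with dense evaluation sets a constant distance away from capacity, at \emph{every} rate. They also show that the proximity gap theorem of \cite{BCIKS20} cannot be extended past the Johnson radius for all RS codes.
\end{enumerate}
To our knowledge, these are the first superpolynomial lists for RS codes of constant rate at any radius bounded away from capacity. Our examples need the characteristic to be bounded, and they reach the Johnson radius only at the rates in (1). We make no claim about prime fields.

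\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and reviews earlier work, and Section~\ref{sec:results} states the results. The characterization is in Section~\ref{sec:char}, the constructions are in Section~\ref{sec:constr}, and the upper bound is in Section~\ref{sec:upper}. Section~\ref{sec:discussion} lists some open questions.

\section{Set-up and Related Work}\label{sec:prelim}
Throughout, $B=GF(q)$ is a subfield of $F=GF(q^t)$, and from now on $n=|F|=q^t$. In asymptotic statements, $q$ is fixed and $t$ grows. We write $g'$ for the formal derivative of $g\in F[X]$. A \emph{root} of a polynomial may lie anywhere in the algebraic closure of $F$.

\subsection{Reed-Solomon Codes and Lists}
\begin{definition}
For $A\subseteq F$ and $k\le|A|$, the code $RS(A,k)$ consists of the functions $A\to F$ given by polynomials of degree less than $k$. Its \emph{rate} is $k/|A|$, and it is \emph{full-length} if $A=F$. We write $\List(A,k,a)$ for the maximum, over all words $y\colon A\to F$, of the number of codewords that agree with $y$ on at least $a$ points.
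\end{definition}

\subsection{Trace Polynomials and Subspace Polynomials}
The \emph{trace} of $F$ over $B$ is given by the polynomial
\[ \tr_{F/B}(X)=X+X^q+\cdots+X^{q^{t-1}}. \]
We call $g\in F[X]$ \emph{$B$-valued} if $g(F)\subseteq B$. A nonconstant $B$-valued polynomial takes some value at least $n/q$ times, so its degree is at least $n/q$. The trace meets this bound. The repair scheme of \cite{GW16} exploits this through the quotients
\[ \frac{\tr_{F/B}(\zeta(X-\alpha^*))}{X-\alpha^*},\qquad \zeta\in F. \]
Their degree is small enough for them to be parity checks of a high-rate RS code. At each $\alpha\ne\alpha^*$, their values lie in a single one-dimensional $B$-subspace.

For a $B$-subspace $K\subseteq F$ of dimension $h$, the \emph{subspace polynomial} of $K$ is $L_K=\prod_{\kappa\in K}(X-\kappa)$. It has the form $\sum_{j=0}^h a_jX^{q^j}$ \cite[Ch.~3]{LN97}, so it defines a $B$-linear map on $F$ with kernel $K$. We will need to prescribe the image of this map rather than its kernel. The following fact is classical.

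\begin{lemma}\label{lem:image}
The map $K\mapsto L_K(F)$ is a bijection from the $B$-subspaces of $F$ of dimension $h$ to those of dimension $t-h$.
\end{lemma}
\begin{proof}
Let $I=L_K(F)$. Then $L_I(L_K(X))$ is monic of degree $n$ and vanishes on $F$, so it equals $X^n-X$. If also $L_{K'}(F)=I$, then $L_I(L_K(X)-L_{K'}(X))=0$. Hence $L_K-L_{K'}$ is constant, and it is zero because it vanishes at $0$. So the map is injective, and the two families of subspaces have the same size.
\end{proof}

\subsection{Existing Results on List Sizes}

\paragraph{Small lists.}
Rudra and Wootters \cite{RW14} showed that random evaluation points can beat the Johnson bound at low rate. Later work showed that generic points \cite{BGM23}, and random points from fields of polynomial \cite{GZ23} or linear size \cite{AGL24}, achieve capacity. These results do not cover full-length codes.

\paragraph{Large lists.}
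The Johnson bound is known to be tight for certain codes that are not RS codes \cite{GRS00,GSh03}. For RS codes of constant rate, a pigeonhole argument gives superpolynomial lists within $O(1/\log n)$ of capacity \cite{JH01}.

Two earlier works are closest to ours. Guruswami and Rudra \cite{GR06} used subfield-valued polynomials to prove that the Guruswami-Sudan bound is tight for \emph{list recovery}, where each position comes with several candidate symbols. Their argument does not give this for list decoding. Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR10} used subspace polynomials that share their top coefficients. They obtain superpolynomial lists when the rate tends to $0$. At constant rate their subspaces have constant codimension, so there are only polynomially many of them.

\paragraph{Quadratic forms.}
The quadratic forms that we use are not new. They give minimum-weight codewords of certain BCH codes, which have been studied in \cite{Ber70,KL72,DG75,ACS92} for $q=2$ and in \cite{Li17} for general $q$. Similarly, identities like those in Lemma~\ref{lem:shape} below are familiar from the study of polynomials with minimal value sets \cite{CLMS61}. What we add is the observation that these forms yield RS codewords clustered around one word, just outside the Johnson radius. We construct and count the forms directly, so we do not rely on the known weight enumerators.

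\section{Results Overview}\label{sec:results}
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power, let $t$ be even, and let $F=GF(q^t)$ and $n=q^t$. Let $\rho\in\{1/q,\,1-1/q\}$ and $k=\rho^2n$. For every integer $h$ with $1\le h\le t/6$, there are at least
\[ q^{h(t-3h-4)} \]
polynomials in $F[X]$ of degree less than $k$ that each agree with $X^{\rho n}$ on at least $\sqrt{kn}-q^h\sqrt n$ points of $F$.
\end{theorem}

For instance, take the code of length $2^{32}$ and rate $1/4$, whose Johnson radius is $1/2$. With $h=5$, the theorem gives $2^{65}$ codewords within relative distance $1/2+2^{-11}$ of one word.

In the permitted range of $h$, the list has size at least $n^{h(1/2-4/t)}$. Choosing $h=\lfloor t/6\rfloor$ or $h=\min\{\lfloor\log_q s\rfloor,\lfloor t/6\rfloor\}$ gives the two parts of the next corollary.

\begin{cor}\label{cor:tight}
For the codes in Theorem~\ref{thm:main},
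\[ \List\big(F,k,\sqrt{kn}-n^{2/3}\big)\ \ge\ n^{(1/12-o(1))\log_q n}. \]
Moreover, $\List(F,k,\sqrt{kn}-s\sqrt n)\ge n^{\omega(1)}$ whenever $s=s(n)\to\infty$.
\end{cor}

The condition $s\to\infty$ cannot be weakened. In Section~\ref{sec:upper} we deduce the following from the linear programming bound for spherical codes.

\begin{theorem}\label{thm:upper}
Fix $R\in(0,1)$ and $s\ge1$. For all sufficiently large $n$ for which $k=Rn$ is an integer,
\[ \List\big(F,k,\sqrt{kn}-s\sqrt n\big)\ \le\ n^{54s^2/(1-\sqrt R)^2}. \]
\end{theorem}

We give two further applications. The first covers all rates and all dense evaluation sets.

\begin{cor}\label{cor:rates}
Fix a prime $p$, a rate $R\in(0,1)$ and a density $\lambda\in(0,1]$. Let $q$ be a power of $p$ with $q\ge 2/(\lambda R(1-R))$, and let $\eta=(1-R)/(3q)$. Then for all large even $t$ and every $A\subseteq GF(q^t)$ with $|A|\ge\lambda q^t$,
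\[ \List\big(A,\lceil R|A|\rceil,(R+\eta)|A|\big)\ \ge\ |A|^{\Omega(\log|A|)}. \]
\end{cor}

The second concerns \emph{proximity gaps}, which are used to analyze RS-based proof systems. Fix a radius below the Johnson radius. The theorem of \cite{BCIKS20} says that if $u_0+\gamma u_1$ is within this radius of an RS code for more than a fixed polynomial number of scalars $\gamma$, then so are $u_0$ and $u_1$. For our codes, no polynomial suffices just past the Johnson radius.

\begin{cor}\label{cor:gaps}
Let $F$ and $k$ be as in Theorem~\ref{thm:main}. Fix an integer $C\ge2$, and let $E$ be the extension of $F$ of size $n^C$. For large $n$ there are words $u_0,u_1\colon F\to E$ such that:
\begin{itemize}
\item for at least $n^{C-1}/3$ values $\gamma\in E$, the word $u_0+\gamma u_1$ agrees with some polynomial in $E[X]$ of degree less than $k$ on at least $\sqrt{kn}-n^{2/3}$ points;
\item $u_1$ agrees with each such polynomial on at most $k$ points.
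\end{itemize}
\end{cor}

The proof of Theorem~\ref{thm:main} has three steps. First, every $B$-valued polynomial $g$ of degree slightly above $n/q$ can be written as $X^{n/q}U+V$, where $U$ has very small degree and $V$ has degree about $n/q^2$. So at the zeros of $g$, which make up about a $1/q$ fraction of $F$, the word $X^{n/q}$ agrees with $-V/U$ wherever this is defined. These are the Johnson parameters, but $-V/U$ is only a rational function. Second, we show that it is a polynomial exactly when $g$ vanishes at all of its critical points. Third, we build many such $g$ by composing a quadratic form with subspace polynomials.

\section{Characterization of trace polynomials that give codewords}\label{sec:char}
In this section, $g\in F[X]$ is a nonconstant $B$-valued polynomial of degree
\begin{equation}\label{eq:degree}
d=\frac nq+e,\qquad\text{where}\quad 0\le e<\frac{n}{q(q-1)}.
\end{equation}
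Notice that \eqref{eq:degree} implies $d<n$ and $qe+1\le d$.

\begin{lemma}\label{lem:shape}
There are $U,V\in F[X]$, with $\deg U=e$ and $\deg V\le d/q$, such that
\[ g=X^{n/q}U+V,\qquad g'=U^q,\qquad g^q-g=(X^n-X)\,U^q. \]
\end{lemma}
\begin{proof}
The polynomial $g^q-g$ has degree $qd$ and vanishes on $F$. So it equals $(X^n-X)M$ for some $M$ of degree $qe$. Rearranging,
\[ g^q=X^nM+(g-XM). \]
The second summand has degree at most $d<n$, so the two summands have no monomial in common. Every exponent in $g^q$ is a multiple of $q$, and so is $n$. Hence $M$ and $g-XM$ both lie in $F[X^q]$.

Every element of $F$ is a $q$-th power, so we may write $M=U^q$ and $g-XM=V^q$. The degrees of $U$ and $V$ are as claimed. Taking $q$-th roots in the display gives $g=X^{n/q}U+V$, and differentiating $g=XU^q+V^q$ gives $g'=U^q$.
\end{proof}

\begin{theorem}\label{thm:char}
With $g,U,V$ as above, the following are equivalent.
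\begin{itemize}
\item[(1)] Every root of $g'$ is a root of $g$.
\item[(2)] Every nonzero $b\in B$ is the value of $g$ at exactly $d$ points of $F$.
\item[(3)] $U$ divides $V$.
\end{itemize}
When these hold, $g=P\cdot U^q$, where $P$ is squarefree and its roots are the zeros of $g$ in $F$.
\end{theorem}
\begin{proof}
We use the factorization $g^{q-1}-1=\prod_{b\in B\setminus\{0\}}(g-b)$, together with the identity
\begin{equation}\label{eq:factor}
g\cdot(g^{q-1}-1)=(X^n-X)\,U^q
\end{equation}
from Lemma~\ref{lem:shape}.

Suppose that (1) holds. Then $g^{q-1}-1$ has no root in common with $U$, so by \eqref{eq:factor} it divides $X^n-X$. Hence each factor $g-b$ has $d$ distinct roots in $F$, which is (2).

Suppose that (2) holds. Then $g^{q-1}-1$ has $(q-1)d$ distinct roots in $F$, so $X^n-X=P\cdot(g^{q-1}-1)$ for some polynomial $P$. This $P$ is squarefree, and its roots are the remaining points of $F$, namely the zeros of $g$. Cancelling in \eqref{eq:factor} gives $g=PU^q$. In particular $U$ divides $g-X^{n/q}U=V$, which is (3).

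Finally, (3) implies that $U$ divides $g$. Since $g'=U^q$, this gives (1).
\end{proof}

Each such $g$ gives two codewords. One comes from its zero set, and the other from the complement of one of its other level sets.

\begin{cor}\label{cor:codewords}
Suppose that $e>0$, and that every root of $g'$ lies in $F$ and is a root of $g$. Let $\rho\in\{1/q,\,1-1/q\}$. Then there is a polynomial $c\in F[X]$ such that:
\begin{itemize}
\item[(a)] $\deg c<\rho^2n$;
\item[(b)] $c$ agrees with $X^{\rho n}$ on at least $\rho n-(q-1)e$ points of $F$;
\item[(c)] the multiple roots of $X^{\rho n}-c$ are exactly the roots of $g'$.
\end{itemize}
\end{cor}
\begin{proof}
For $\rho=1/q$, let $c=-V/U$, which is a polynomial by Theorem~\ref{thm:char}. Its degree is at most
\[ \frac dq-e=\frac n{q^2}-\Big(1-\frac1q\Big)e<\frac n{q^2}. \]
Moreover,
\[ X^{n/q}-c=\frac gU=P\cdot U^{q-1}. \]
The polynomial $P$ has $d-qe=n/q-(q-1)e$ distinct roots in $F$, which gives (b). It is squarefree, and by hypothesis its roots include those of $U$, which gives (c).

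For $\rho=1-1/q$, let $P_1=(X^n-X)/(g-1)$. By Theorem~\ref{thm:char}, this is a squarefree polynomial, and its roots are the $n-d=\rho n-e$ points of $F$ at which $g\ne1$. These include the roots of $U$. Therefore
\[ c=X^{\rho n}-U\cdot P_1 \]
satisfies (b) and (c). For (a), substitute $g=X^{n/q}U+V$ and use $\rho n+n/q=n$ to get
\[ c\cdot(g-1)=X^{\rho n}(X^{n/q}U+V-1)-U\cdot(X^n-X)=X^{\rho n}(V-1)+XU. \]
Since $e<\rho n$, the right side has degree at most $\rho n+d/q$. Thus
\[ \deg c\le\rho n+\frac dq-d=\rho(n-d)=\rho^2n-\rho e<\rho^2n.\qedhere \]
\end{proof}

\begin{remark}[The linear case]
The trace polynomials $\tr_{F/B}(\zeta(X-\alpha^*))$ of \cite{GW16} are the case $e=0$ of Theorem~\ref{thm:char}. There $U$ is a constant, so the three conditions hold trivially. These polynomials give about $n$ codewords of degree at most $n/q^2$ with agreement $n/q$, as in \cite{BKR10}. Allowing $e>0$ costs little in agreement, but it gives us many more polynomials to choose from.
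\end{remark}

\section{Constructions of large lists}\label{sec:constr}
By Corollary~\ref{cor:codewords}, it remains to find many $B$-valued polynomials of low degree that vanish at their critical points. We do this in Section~\ref{sec:main}, and we derive the two applications in Sections~\ref{sec:rates} and~\ref{sec:gaps}.

\subsection{Full-Length Codes: Meeting the Johnson Bound}\label{sec:main}
We recall the statement to be proved.

\begin{theorem*}[Theorem~\ref{thm:main}]
Let $t$ be even, $1\le h\le t/6$, and $\rho\in\{1/q,\,1-1/q\}$. At least $q^{h(t-3h-4)}$ polynomials of degree less than $\rho^2n$ agree with $X^{\rho n}$ on at least $\rho n-q^h\sqrt n$ points of $F$.
\end{theorem*}

Let $F_0\subseteq F$ be the subfield of size $\sqrt n=q^{t/2}$. For $y\in F$, define
\[ N(y)=\tr_{F_0/B}\big(y^{1+\sqrt n}\big)=\sum_{i=0}^{t/2-1}y^{q^i}\,y^{q^{i+t/2}}. \]
This is a quadratic form on the $B$-vector space $F$. Its polar form
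\[ \ip yz=N(y+z)-N(y)-N(z)=\tr_{F/B}\big(y\,z^{\sqrt n}\big) \]
is symmetric and nondegenerate. We write $W^\perp$ for orthogonal complements under this form. A subspace $W$ is \emph{totally singular} if $N$ vanishes on it, and in that case $W\subseteq W^\perp$.

Let $W$ be a totally singular subspace of dimension $h$. By Lemma~\ref{lem:image}, there is a unique subspace $K$ of dimension $h$ with $L_K(F)=W^\perp$. Let $g_W$ be the polynomial of degree less than $n$ such that
\[ g_W(x)=N(L_K(x))\qquad\text{for all }x\in F, \]
and let
\[ Z_W=\{x\in F: L_K(x)\in W\}. \]
Since $W$ lies in the image of $L_K$, the set $Z_W$ is a subspace of dimension $2h$. It contains $K$.

\begin{lemma}\label{lem:forms}
The polynomial $g_W$ is nonconstant and $B$-valued, and it has degree $n/q+e$ with $0<e\le q^{h-1}\sqrt n$. The set of roots of $g_W'$ is exactly $Z_W$, and $g_W$ vanishes on $Z_W$.
\end{lemma}
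\begin{proof}
Write $g=g_W$ and $w=t/2-h$, so that $w\ge2$. Clearly $g$ is $B$-valued and $g(0)=0$. If $g$ were constant, then $N$ would vanish on $W^\perp$. This would give $W^\perp\subseteq(W^\perp)^\perp=W$, which is impossible because $t-h>h$.

Next we bound the degree. Substitute $L_K(x)=\sum_{j=0}^ha_jx^{q^j}$ into $N$. The result is a linear combination of products
\[ x^{q^{i+j}}\,x^{q^{i+t/2+j'}},\qquad 0\le j,j'\le h. \]
The two exponents of $q$ differ by $t/2+j'-j$, which lies between $w$ and $t-w$. Because $x^{q^t}=x$ on $F$, we may reduce them modulo $t$. This shows that
\begin{equation}\label{eq:monomials}
g=\sum_{\substack{0\le i<j\le t-1\\ w\le j-i\le t-w}}c_{ij}\,X^{q^i+q^j}
\end{equation}
for some $c_{ij}\in F$. Indeed, the right side has the correct values on $F$, and its degree is at most $q^{t-1}+q^{t-1-w}<n$. So $e\le q^{t-1-w}=q^{h-1}\sqrt n$. In particular $e\le n/q^2$, so \eqref{eq:degree} holds and Lemma~\ref{lem:shape} applies to $g$.

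Only the terms of \eqref{eq:monomials} with $i=0$ survive differentiation, so
\[ g'=\sum_{j=w}^{t-w}c_{0j}X^{q^j}. \]
This polynomial is nonzero by Lemma~\ref{lem:shape}. It is the $q^w$-th power of a polynomial of degree at most $q^{t-2w}=q^{2h}$. Hence \emph{$g'$ has at most $q^{2h}$ distinct roots}.

We now exhibit that many. Let $z\in Z_W$ and $x\in F$. Since $L_K(x)\in W^\perp$ and $L_K(z)\in W$,
\[ g(x+z)=N(L_K(x))+\ip{L_K(x)}{L_K(z)}+N(L_K(z))=g(x). \]
As $\deg g<n$, it follows that $g(X+z)=g(X)$ as polynomials. Therefore $g(z)=g(0)=0$ and $g'(z)=g'(0)=0$. Since $|Z_W|=q^{2h}$, the elements of $Z_W$ are all of the roots of $g'$. Finally, $g'=U^q$ has a root, so $e=\deg U>0$.
\end{proof}

\begin{lemma}\label{lem:count}
As $W$ ranges over the totally singular subspaces of dimension $h$, the subspace $Z_W$ takes at least $q^{h(t-3h-4)}$ different values.
\end{lemma}
\begin{proof}
We use Warning's second theorem \cite[Ch.~6]{LN97}. It states that if polynomials in $t$ variables over $GF(q)$ have a common zero in $GF(q)^t$, and their degrees sum to $D<t$, then they have at least $q^{t-D}$ common zeros there.

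We build an ordered basis of $W$ one vector at a time. Suppose that the first $j<h$ vectors span a totally singular subspace $W_j$. The next vector may be any $z\notin W_j$ with $z\in W_j^\perp$ and $N(z)=0$. The last two conditions consist of $j$ linear equations and one quadratic equation, and $z=0$ solves them. Since $2j+3\le t$, the number of choices is at least
\[ q^{t-j-2}-q^j\ \ge\ q^{t-j-3}. \]
Each $W$ has at most $q^{h^2}$ ordered bases. So the number of subspaces $W$ is at least
\[ q^{-h^2}\prod_{j=0}^{h-1}q^{t-j-3}=q^{ht-3h^2/2-5h/2}. \]

Different $W$ give different $K$, because $W=L_K(F)^\perp$. Also $K\subseteq Z_W$, and a space of dimension $2h$ has fewer than $4q^{h^2}\le q^{h^2+2}$ subspaces of dimension $h$. Hence the number of different $Z_W$ is at least
\[ q^{ht-5h^2/2-5h/2-2}\ \ge\ q^{h(t-3h-4)}, \]
where the last step uses $h^2+3h\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
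By Lemma~\ref{lem:forms}, we may apply Corollary~\ref{cor:codewords} to each $g_W$. This gives a polynomial $c_W$ of degree less than $k=\rho^2n$. The number of points at which it agrees with $X^{\rho n}$ is at least
\[ \rho n-(q-1)q^{h-1}\sqrt n\ \ge\ \sqrt{kn}-q^h\sqrt n. \]
We can recover $Z_W$ from $c_W$, as the set of multiple roots of $X^{\rho n}-c_W$. So by Lemma~\ref{lem:count}, at least $q^{h(t-3h-4)}$ of the polynomials $c_W$ are distinct.
\end{proof}

\subsection{Other Rates and Other Evaluation Sets}\label{sec:rates}
To raise the rate, we force agreement on a fixed set of points. To handle an arbitrary evaluation set, we apply a random affine substitution.

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
Let $m=|A|$, $k=\lceil Rm\rceil$ and $k_0=n/q^2$. The choice of $q$ gives
\[ k_0\le\frac{m}{\lambda q^2}\le\frac{R(1-R)m}{2q}\le k. \]
Apply Theorem~\ref{thm:main} with $\rho=1/q$ and $h=\lfloor t/6\rfloor$. We get $n^{\Omega(\log n)}$ polynomials $c$ of degree less than $k_0$. Each agrees with $y=X^{n/q}$ on a set $S_c\subseteq F$ of density at least $\sigma=1/q-n^{-1/3}$.

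Fix $T\subseteq A$ of size $k-k_0$, and let $\Pi=\prod_{\alpha\in T}(X-\alpha)$. Let $\phi$ be a uniformly random invertible affine map of $F$. It sends any two distinct points to a uniformly random pair of distinct points. So for fixed $c$, the events $\phi(\alpha)\in S_c$, for $\alpha\in A\setminus T$, have pairwise covariances at most $0$. The number of them that occur has mean at least $\sigma(m-k)$ and variance at most $m/4$. By Chebyshev's inequality, it is at least $\sigma(m-k)-\sqrt m$ with probability at least $3/4$. Fix a map $\phi$ for which this holds for at least half of the polynomials $c$.

For these $c$, the polynomials $\Pi\cdot(c\circ\phi)$ are distinct and have degree less than $k$. Each agrees with the word $\Pi\cdot(y\circ\phi)$ on $T$, and on $A\cap\phi^{-1}(S_c)$. The total agreement is at least
\[ k-k_0+\sigma(m-k)-\sqrt m\ \ge\ \Big(R+\frac{1-R}{2q}-o(1)\Big)m, \]
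which exceeds $(R+\eta)m$ for large $t$.
\end{proof}

\subsection{Proximity Gaps}\label{sec:gaps}
The passage from a large list to a bad line is known \cite{BCHKS25,CS25}. We include the short argument to keep the paper self-contained.

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Let $y=X^{\rho n}$. For large $n$, Theorem~\ref{thm:main} with $h=\lfloor t/6\rfloor$ gives $\ell\ge|E|$ polynomials $c$ of degree less than $k$, each agreeing with $y$ on at least $\sqrt{kn}-n^{2/3}$ points.

Two of them take the same value at a random $\beta\in E\setminus F$ with probability at most $k/(|E|-n)\le2n/|E|$. So for some $\beta$, at most $\ell+2n\ell^2/|E|$ ordered pairs $(c,\tilde c)$ satisfy $c(\beta)=\tilde c(\beta)$. By Cauchy-Schwarz, the number of distinct values $c(\beta)$ is at least
\[ \frac{\ell^2}{\ell+2n\ell^2/|E|}\ \ge\ \frac{|E|}{3n}. \]

Define $u_0(x)=y(x)/(x-\beta)$ and $u_1(x)=-1/(x-\beta)$ for $x\in F$. If $\gamma=c(\beta)$, then $u_0+\gamma u_1$ agrees with the polynomial $(c-\gamma)/(X-\beta)$ wherever $y$ agrees with $c$. This proves the first item. For the second, let $f\in E[X]$ have degree less than $k$. Every point at which $f$ agrees with $u_1$ is a root of $(X-\beta)f+1$, which is a nonzero polynomial of degree at most $k$.
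\end{proof}

\section{Upper bounds}\label{sec:upper}
We now show that the lists cannot become superpolynomial any earlier than they do in Corollary~\ref{cor:tight}. The argument is an instance of the method of \cite{DGS77,KL78}, and it uses only the distance of the code.

\begin{theorem*}[Theorem~\ref{thm:upper}]
For fixed $R\in(0,1)$ and $s\ge1$, and for large $n$ with $k=Rn$,
\[ \List(F,k,\sqrt{kn}-s\sqrt n)\le n^{54s^2/(1-\sqrt R)^2}. \]
\end{theorem*}

We need some standard facts from \cite{DGS77}. Let $G_0=1,G_1,G_2,\dots$ be the Gegenbauer polynomials, with positive leading coefficients, that are orthonormal for the distribution of the inner product of two independent uniform unit vectors in $\mathbb R^n$. They satisfy $G_i(1)^2\le n^i$ and
\[ xG_i=b_{i+1}G_{i+1}+b_iG_{i-1},\qquad b_i=\sqrt{\frac{i(i+n-3)}{(2i+n-2)(2i+n-4)}}\qquad(i\ge1). \]
Each product $G_iG_j$ is a nonnegative combination of the $G$'s. Finally, suppose that $f=\sum_if_iG_i$ has all $f_i\ge0$, that $f_0>0$, and that $f\le0$ on $[-1,\eps]$. Then any set of unit vectors in $\mathbb R^n$ with pairwise inner products at most $\eps$ has size at most $f(1)/f_0$.

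\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $a=\lceil\sqrt{kn}-s\sqrt n\,\rceil$ and $\theta=a/n$, so that $\theta\to\sqrt R$. For each codeword in the list, choose a set $S$ of exactly $a$ points at which it agrees with the received word. Form the unit vector
\[ \frac{\mathbf 1_S-\theta\mathbf 1}{\sqrt{n\theta(1-\theta)}}\in\mathbb R^n. \]
The sets belonging to two different codewords share fewer than $k$ points. So for large $n$, the inner product of the corresponding vectors is at most
\[ \frac{k-a^2/n}{n\theta(1-\theta)}\ \le\ \frac{2s\sqrt k}{n\theta(1-\theta)}\ \le\ \eps:=\frac{\tau}{\sqrt n},\qquad\text{where }\tau=\frac{3s}{1-\sqrt R}. \]

Let $j=\lceil5\tau^2\rceil$. Since $b_j=(1+o(1))\sqrt{j/n}$, we have $b_j\ge2\eps$ for large $n$. Put $\psi=G_{j-1}+G_j$ and $f=(x-\eps)\psi^2$. Then $f\le0$ on $[-1,\eps]$, and
\[ (x-\eps)\psi=b_{j-1}G_{j-2}+(b_j-\eps)(G_{j-1}+G_j)+b_{j+1}G_{j+1}. \]
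All of these coefficients are nonnegative, and hence so are those of $f$. By orthonormality, $f_0=2(b_j-\eps)\ge2\eps$. Also $f(1)\le\psi(1)^2\le4n^j$. The list therefore has size at most
\[ \frac{2n^j}{\eps}\ \le\ n^{j+1}\ \le\ n^{6\tau^2}.\qedhere \]
\end{proof}

\section{Discussion}\label{sec:discussion}
We have seen that the algebraic structure of Reed-Solomon codes does not always improve on the Johnson bound. For full-length codes of rates $1/q^2$ and $(1-1/q)^2$, the lists stop being polynomial just $\omega(\sqrt n)$ errors past the Johnson radius. The cause is the supply of low-degree polynomials with values in a subfield, which is also what makes RS codes cheap to repair. Any general improvement on the Johnson bound must therefore restrict the rate, the field or the evaluation points.

Several questions remain.
\begin{enumerate}
\item What happens at other rates? Corollary~\ref{cor:rates} gives a constant gap to capacity at every rate, but we do not know whether the Johnson radius is ever the threshold when $\sqrt R$ is not of the form $1/q$ or $1-1/q$.
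\item How large can the lists be? Ours have size $n^{\Theta(\log n)}$. By Theorem~\ref{thm:char}, larger lists would follow from a larger supply of low-degree $B$-valued polynomials that vanish at their critical points. On the other hand, our results do not rule out a quasi-polynomial-time decoder beyond the Johnson radius.
\item Which evaluation sets have large lists? We handle dense subsets of a field, and a subfield viewed inside a larger field. We do not know what happens for a general additive subspace of a much larger field.
\end{enumerate}

\end{document}
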